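# Exact Lagrangian fillings split along spheres, and the nearby Lagrangian conjecture for open surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** If a Legendrian link passes twice through a Weinstein 1-handle of a Liouville 4-manifold, then every exact Lagrangian filling of it is Hamiltonian isotopic to one that crosses the handle in a single standard band. We deduce the nearby Lagrangian conjecture for every open surface of finite type, orientable or not. We also deduce that every exact filling of a Legendrian connected sum is a boundary connected sum of fillings.

## 1. Introduction

Ng, Rutherford, Shende, Sivek and Zaslow [NRSSZ] identified augmentations of a Legendrian link with sheaves, and noted that isotopic exact fillings give isomorphic objects. These invariants have since distinguished many fillings. The central open question is the converse: does the algebra classify the geometry? Casals conjectures that it does for positive braid closures, whose fillings should correspond bijectively to cluster seeds [C]. Every seed is realized by a filling [CG], but upper bounds on the number of fillings are scarce. The model case of the question is Arnold's nearby Lagrangian conjecture.

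**Previous results.**

- In the 4-ball, the known non-empty classifications are for the unknot (Eliashberg–Polterovich [EP]) and the Hopf link (Thomson [Th]).
- For open surfaces, the nearby Lagrangian conjecture is known for the plane [EP] and the cylinder (Dimitroglou Rizell [DR]).
- For closed surfaces it is known for $S^2$ and $\mathbb{RP}^2$ (Hind [H]), for $T^2$ (Dimitroglou Rizell–Goodman–Ivrii [DGI]), and very recently for the Klein bottle [KB].
- In general, a closed connected exact Lagrangian in a cotangent bundle is homotopy equivalent to the base (Abouzaid [A], Kragh [K]).
- Côté and Dimitroglou Rizell [CD] proved the analogous uniqueness theorem for cotangent *fibres* of open surfaces.

To my knowledge, the conjecture was not known for any surface of negative Euler characteristic.

**Theorem 1.** *Let $\Sigma$ be the interior of a compact connected surface with non-empty boundary. Let $L\subset T^*\Sigma$ be a properly embedded exact Lagrangian that agrees with the zero section outside a compact set. Then $L$ is isotopic to the zero section through exact Lagrangians that are fixed outside a compact set. If $\lambda_{\rm can}|_L$ has a compactly supported primitive, the isotopy can be generated by a compactly supported Hamiltonian.*

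So the Legendrian link $\partial\Sigma\subset\#^k(S^1\times S^2)$ has exactly one exact filling, whatever the genus of $\Sigma$.

Theorem 1 follows from a splitting theorem. Let $(X,\omega=d\lambda)$ be the completion of a 4-dimensional Liouville domain. A **filling** is a properly embedded Lagrangian $L\subset X$, without closed components, such that $\lambda|_L$ has a compactly supported primitive. Outside a compact set it is the cone on a Legendrian link. We make no assumption on orientability or the Maslov class. A primitive that is only locally constant at infinity can be normalized by pushing a long stretch of each end slightly in the Reeb direction.

A **neck** in $X$ is a properly embedded copy of
$$T=\{(z,w)=(q_1,p_1,q_2,p_2)\in\mathbb R^4:\ |q_2|\le1\}$$
on which, for some $\kappa\in(0,1)$,
$$\lambda=\lambda_1+p_2\,dq_2,\qquad \lambda_1=(1-\kappa)p_1\,dq_1-\kappa q_1\,dp_1 .$$
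This is a completed Weinstein 1-handle in Morse–Bott form. Put $H_0=\{q_2=0\}\subset T$, and let $B=\{p_1=p_2=0\}\subset T$ be the standard band.

**Theorem 2.** *Let $L$ be a filling such that $L\cap T$ agrees with $B$ outside a compact set. After a compactly supported Hamiltonian isotopy, $L$ agrees with $B$ in $\{|q_2|\le\delta\}\subset T$ for some $\delta>0$.*

**Corollary 3.** *Let $M$ be any closed connected surface. A closed exact Lagrangian in $T^*M$ that meets some fibre transversely in exactly one point is Hamiltonian isotopic to the zero section.*

**Corollary 4.** *Every filling of a Legendrian connected sum $\Lambda_1\#\Lambda_2$ is Hamiltonian isotopic to the boundary connected sum of a filling of $\Lambda_1$ and a filling of $\Lambda_2$.*

For example, the closure of $\sigma_1^2\cdots\sigma_k^2$ is a connected sum of $k$ Hopf links. By Corollary 4 and [Th] it has at most $2^k$ orientable fillings, and by [CG] it has at least that many. This is the count predicted by Casals.

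I do not prove the conjecture for closed surfaces without the hypothesis of Corollary 3. Nor do I classify the fillings of prime links such as the trefoil.

**Method.** We fill the belt sphere of the handle by holomorphic discs, following Gromov and Eliashberg [G, E]. We then stretch the neck along $L$, as in [EGH, H, DGI], using a hyperbolic metric with convex boundary. Exactness and a convex hull principle force any disc that comes near $L$ to follow a single simple geodesic. After a modification and a second stretching, exactly one disc meets $L$. Finally we straighten the hypersurface swept out by the discs, using the holonomy correction of [EP].

Sections 2–6 prove Theorem 2, and Section 7 derives the rest.

## 2. Walls of holomorphic discs

### The domain

Fix $R$ with $|p_2|<R-1$ on $L\cap T$. Put $g(z)=\frac12(\kappa q_1^2+(1-\kappa)p_1^2)$. Choose an even function $\psi(p_2)$ with $p_2\psi'\ge0$, with $\psi=0$ for $|p_2|\le R+1$, and with $\psi'=p_2$ for $|p_2|\ge R+2$.

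For large $C$, the hypersurface $\{g+\psi=C\}\subset T$ is transverse to the Liouville field. Such hypersurfaces are graphs in the symplectization end. So there is a Liouville domain $\Omega$, with completion $X$, such that
$$\Omega\cap\{|q_2|\le\tfrac12\}=\{g+\psi\le C,\ |q_2|\le\tfrac12\}.$$
Take $C$ and $\Omega$ so large that, off a compact subset of $\operatorname{int}\Omega$, the Lagrangian $L$ is conical and $L\cap T=B$. Write
$$\xi=\ker\lambda|_{\partial\Omega},\qquad S=L\cap\Omega,\qquad \Delta=\{g\le C\}\subset\mathbb R^2,$$
$$\Delta_c=\Delta\times\{(0,c)\},\qquad K=\bigcup_{|c|\le R}\partial\Delta_c .$$

The annulus $K\subset\partial\Omega$ is Lagrangian, and $\xi\cap TK$ is spanned by $\partial_{p_2}$. It meets $L$ in two points $x_\pm$. The two components of $\Omega\cap H_0\cap\{|p_2|\ge R-1\}$ are the **caps**. They miss $L$.

### Almost complex structures

We use $\omega$-tame almost complex structures on $\Omega$ that preserve $\xi$. The Cayley transform, based at a compatible structure preserving $\xi$, identifies these pointwise with a convex set. We can therefore patch them, and join two of them by a path that is constant where they agree. For each of them $\partial\Omega$ is strictly pseudoconvex.

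One such structure $J_0$ makes all the horizontal discs $\Omega\cap\{w=(0,c)\}$ holomorphic. To construct it, let $j\partial_{p_i}=\partial_{q_i}$, so that $\lambda_1\circ j=dg$. For $z\ne0$, let $\Theta$ be the unique anti-linear map from the $w$-plane to the $z$-plane with
$$\lambda_1\circ\Theta=(\psi'-p_2)\,dp_2.$$
Multiply $\Theta$ by a cutoff equal to $0$ for $g\le C/4$ and to $1$ for $g\ge C/2$. On $\Omega\cap\{|q_2|\le\frac12\}$ set
$$J_0(\dot z,\dot w)=(j\dot z+\Theta\dot w,\ j\dot w).$$
Since $\|\Theta\|=O(C^{-1/2})$, this is tame for large $C$. Along $\partial\Omega$ we have $\lambda\circ J_0=d(g+\psi)$, so $J_0$ preserves $\xi$. Extend it over $\Omega$.

Call $J$ **admissible** if it is tame, preserves $\xi$, and equals $J_0$ at all points of the caps. A **leaf** for $J$ is a $J$-holomorphic disc homotopic to $\Delta_0$ in $(\Omega,K)$. Since $K$ is Lagrangian, all leaves have area $A_0=\operatorname{area}\Delta$.

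The next statement is the classical theorem on filling by holomorphic discs [G, E], applied to the sphere $H_0\cap\partial\Omega$. See [Y, GZ] for the analysis, including adjunction and positivity of intersections at the boundary.

**Proposition 5.** *Let $J$ be admissible.*

1. *The leaves are embedded, pairwise disjoint, and meet $\partial\Omega$ transversely and only along their boundaries. These boundaries are graphs over $\partial\Delta$ and foliate $K$.*
2. *The leaves are the slices of a smooth embedding $\Delta\times[-R,R]\to\Omega$. The slices with $|c|\ge R-1$ are the discs $\Delta_c$, and the others miss the caps.*
3. *A smooth path of admissible structures gives a smooth isotopy of these embeddings.*

We call the union of the leaves the **wall** of $J$.

We recall why the theorem applies. By the maximum principle and Hopf's lemma, a non-constant disc with boundary on $K$ is transverse to $\partial\Omega$, and its boundary is positively transverse to $\xi$. Its boundary therefore covers $\partial\Delta$ with positive degree. Leaves have degree one and $\omega$ is exact, so nothing bubbles.

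Adjunction and positivity of intersections make the leaves embedded and disjoint from one another. They also separate the non-standard leaves from the horizontal discs of the caps, which therefore act as barriers. Embedded discs of Maslov index 2 are automatically regular, and their non-zero normal variations have no zeros. So, for every admissible $J$, the leaves are smoothly parametrized by the point where they cross the vertical segment of $K$ through $x_+$.

## 3. The model near $L$

For a Riemannian surface we identify covectors with vectors, and write points of the cotangent bundle as $(x,\eta)$. We write $v^h$ and $v^v$ for the horizontal and vertical lifts of a tangent vector $v$.

**Lemma 6.** *The surface $S$ has a metric of curvature $-1$ with strictly convex boundary, and a Weinstein neighbourhood $N=\{|\eta|\le r_0\}\subset T^*S$ in $\Omega$, such that:*

1. *$N\cap\partial\Omega$ is the part of $N$ over $\partial S$;*
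2. *$N\cap K=F_+\cup F_-$, where $F_\pm$ is the fibre of $N$ over $x_\pm$;*
3. *on $N\cap\partial\Omega$, the plane $\xi$ is spanned by $e^h$ and $e^v$, where $e$ is a unit tangent vector to $\partial S$.*

*Proof.* Near $x_\pm$, the boundary $\partial\Omega$ has coordinates $\theta=q_2$, $y=p_2$ and $\zeta$, where $d\zeta=-\lambda_1|_{\partial\Delta}$. In these coordinates $\lambda=y\,d\theta-d\zeta$, $\partial S=\{y=\zeta=0\}$ and $K=\{\theta=0\}$. We may reverse the signs of both $\theta$ and $y$, and shift $\theta$. The relative Legendrian neighbourhood theorem then extends these coordinates along $\partial S$.

In the Liouville collar, $\lambda=t(y\,d\theta-d\zeta)$ with $t\le1$. Setting $p_\theta=ty$ and $p_t=\zeta$ gives
$$\lambda=p_\theta\,d\theta+p_t\,dt-d(t\zeta).$$
This is a Weinstein neighbourhood near $\partial S$ satisfying (1) and (2). The relative Weinstein theorem extends it over $S$. In these coordinates $\xi=\ker(p_\theta\,d\theta-dp_t)$.

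Each component of $S$ has a hyperbolic metric whose boundary has constant geodesic curvature $k>0$. Take a round disc, or a metric neighbourhood of the convex core of a complete surface with funnel ends. After a diffeomorphism we may assume $\partial_t=\mathbf n/k$ along $\partial S$, where $\mathbf n$ is the outward unit normal. Then $dp_t(e^v)=0$. Since $\nabla_e\mathbf n=ke$, we also have
$$dp_t(e^h)=\langle\eta,e\rangle=p_\theta\,d\theta(e^h).$$
This proves (3). ∎

The universal cover of each component of $S$ is a convex subset of $\mathbb H^2$.

Choose disjoint rectangles $K_\pm\subset K$ of the form (arc of $\partial\Delta$)$\,\times[-R,R]$ around $x_\pm$. Shrink $r_0$ so that $F_\pm\subset K_\pm$ and $N$ misses the caps. Because $L$ is exact, $\lambda-\lambda_{\rm can}$ is exact on $N$. Hence
$$\omega \text{ has a primitive } \lambda' \text{ on } \Omega \text{ with } \lambda'|_N=\lambda_{\rm can}. \tag{3.1}$$

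Fix a smooth function $f:[0,\infty)\to(0,\infty)$ that is constant near $0$ and has $f(\rho)=\rho$ for $\rho\ge\frac12$. On the cotangent bundle of any hyperbolic surface, define a compatible almost complex structure by
$$I v^v=v^h/f(|\eta|),\qquad Iv^h=-f(|\eta|)\,v^v .$$
It has three elementary properties.

**(M1)** On $\{|\eta|\ge\frac12\}$, $I$ is cylindrical for the contact form $\alpha=\lambda_{\rm can}/|\eta|$. That is, it is dilation invariant, sends the radial field to the unit-speed geodesic field, and preserves the contact planes of the levels of $|\eta|$.

**(M2)** Let $\beta$ be a unit-speed geodesic with unit normal $\nu$. The surfaces
$$P(\beta,c)=\{(\beta(s),\ a\beta'(s)+c\,\nu(s)):\ a\in\mathbb R\}$$
have tangent planes spanned by $\beta'^h$ and $\beta'^v$. They are therefore holomorphic, whatever the function $f$. They foliate the hypersurface lying over $\beta$, so every connected holomorphic curve in that hypersurface lies in one of them. The area of $P(\beta,c)\cap\{|\eta|\le\rho\}$ is $2\,\mathrm{length}(\beta)\sqrt{\rho^2-c^2}$.

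**(M3)** For $x\in\mathbb H^2$, compose the lift of the point reflection at $x$ with $\eta\mapsto-\eta$. The result is an anti-holomorphic involution whose fixed set is the fibre over $x$. So holomorphic curves with boundary on a fibre extend by Schwarz reflection.

**Lemma 7 (convex hull principle).** *Let $u=(x,\eta):D'\to T^*\mathbb H^2$ be $I$-holomorphic, where $D'$ is a compact planar domain. Then $x(D')$ lies in the convex hull of $x(\partial D')$.*

*Proof.* In conformal coordinates $(s,t)$, the Cauchy–Riemann equation reads $\nabla_s\eta=fx_t$ and $\nabla_t\eta=-fx_s$. Since the curvature is $-1$,
$$\nabla_s(fx_s)+\nabla_t(fx_t)=-[\nabla_s,\nabla_t]\eta=\langle x_t,\eta\rangle x_s-\langle x_s,\eta\rangle x_t .$$
Let $b$ be a smooth convex function on $\mathbb H^2$, and put $v=b\circ x$. Then
$$(fv_s)_s+(fv_t)_t-\langle x_t,\eta\rangle v_s+\langle x_s,\eta\rangle v_t=f\big(\mathrm{Hess}\,b(x_s,x_s)+\mathrm{Hess}\,b(x_t,x_t)\big)\ge0 .$$
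So $v$ attains its maximum on $\partial D'$.

The signed distance $d$ to a geodesic is convex where it is positive. Take $b=\chi(d)$, with $\chi$ smooth, convex, non-negative and vanishing exactly on $(-\infty,0]$. It follows that every half-plane containing $x(\partial D')$ contains $x(D')$. ∎

## 4. Leaves near $L$ after stretching

Let $I_\tau$ be the pullback of $I$ under $\eta\mapsto\eta/\tau$. It has the same form as $I$, with $f$ replaced by $\tau f(\cdot/\tau)$. It preserves $\xi$ by Lemma 6(3).

For $r\le r_0$, call $J$ **$r$-adapted** if it is admissible and equals $I_r$ on $\{|\eta|\le r\}$. Such structures exist by patching. For $0<\tau\le r$, let $J^\tau$ equal $I_\tau$ on $\{|\eta|\le r\}$ and $J$ elsewhere. By (M1) it is smooth, and it is admissible.

To **rescale** means to apply $\eta\mapsto\eta/\tau$. This identifies $(\{|\eta|\le r\},J^\tau)$ with $(\{|\eta|\le r/\tau\},I)$.

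**Proposition 8.** *Let $J$ be $r$-adapted, put $A=A_0/r$, and let $\tau_i\to0$. Let $u_i:D\to\Omega$ be a leaf for $J^{\tau_i}$ that meets $\{|\eta|\le\tau_i\}$. Then there are a simple geodesic $\beta\subset S$ from $x_-$ to $x_+$, of length at most $A$, and a number $c\in[-1,1]$, such that a subsequence of the rescaled leaves converges to $P(\beta,c)$. The convergence is smooth up to the boundary, with multiplicity one, on every compact subset of $T^*S$.*

*Proof.* We work in rescaled coordinates. Put $M_i=r/\tau_i$ and $\sigma=\log|\eta|$. The part of $u_i$ in $\{|\eta|\le M_i\}$ has $d\lambda_{\rm can}$-area at most $AM_i$.

**Step 1: a good level.** Let $\sigma\in[0,\log M_i]$ be a regular value for both $u_i$ and $u_i|_{\partial D}$. Let $\Gamma(\sigma)\subset D$ be the level set, oriented as the boundary of the sublevel set. By (M1), $u_i^*\alpha$ is positive on $\Gamma(\sigma)$, and $u_i^*d\alpha\ge0$. Define the action
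$$\mathcal A(\sigma)=\int_{\Gamma(\sigma)}u_i^*\alpha .$$
The forms $\alpha$ and $\lambda_{\rm can}$ vanish on $F_\pm$. By Stokes' theorem, $\mathcal A$ is non-decreasing and the sublevel set has area $e^\sigma\mathcal A(\sigma)$. In particular $\mathcal A\le A$. The same two statements hold for each component of a sublevel set separately.

Let $\pi$ be the projection to the contact planes along the radial and geodesic fields. Put $\epsilon(\sigma)=\int_{\Gamma(\sigma)}|\pi\,du_i|$. By the coarea formula and the Cauchy–Schwarz inequality, integrating over the part of $D$ where $m\le\sigma\le m+1$,
$$\int_m^{m+1}\epsilon(\sigma)\,d\sigma\le\Big(\int u_i^*(d\sigma\wedge\alpha)\Big)^{1/2}\Big(\int u_i^*d\alpha\Big)^{1/2}\le A^{1/2}\Big(\int u_i^*d\alpha\Big)^{1/2}.$$
The total integral of $u_i^*d\alpha$ over $0\le\sigma\le\log M_i$ is at most $A$, and $\log M_i\to\infty$. Hence there are regular levels $\sigma_i\to\infty$ with $\epsilon_i:=\epsilon(\sigma_i)\to0$. Let $V\subset D$ be the sublevel set at $\sigma_i$.

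**Step 2: the shape of $V$.** The boundary of $u_i$ is a graph over $\partial\Delta$. So the points of $\partial D$ mapped outside $K_+\cup K_-$ form two arcs $a_1,a_2$.

We claim that every component $E$ of $\overline{D\setminus V}$ contains $a_1$ or $a_2$. Suppose not. Then each arc of $E\cap\partial D$ maps into one rectangle $K_\pm$ and has both ends on $F_\pm$. The form $\lambda'$ of (3.1) is closed on $K_\pm$ and vanishes on $F_\pm$, so its integral over such an arc is zero. The rest of $\partial E$ lies in $\Gamma(\sigma_i)$ with the reversed orientation. Thus $\int_Eu_i^*\omega\le0$, a contradiction. (This use of Stokes' theorem follows [AS].)

Let $W$ be a component of $V$. Each level curve in $\partial W$ cuts off a region of $D$ on its far side. That region contains some $E$, and hence contains $a_1$ or $a_2$. These regions are disjoint, so there are only two possibilities.

- **(i)** $W$ has one level curve. Then $W$ is a disc, bounded either by a level circle or by a level arc together with an arc mapped into one fibre.
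- **(ii)** $W$ has two level curves. Each separates $a_1$ from $a_2$, so both are arcs. Then $W$ is a quadrilateral, whose other two sides map to $F_-$ and $F_+$ respectively.

At most one component has type (ii). Between two of them there would be a component $E$ containing neither $a_1$ nor $a_2$.

**Step 3: level curves are almost geodesics.** Each $W$ is simply connected, so $u_i|_W$ lifts to $T^*\mathbb H^2$. View one of its level curves as a path $\gamma(t)$ in the unit tangent bundle. Let $\varphi$ be the geodesic flow and put $a(t)=\int_0^t\alpha(\gamma')\in[0,A]$.

The path $\varphi^{-a(t)}\gamma(t)$ has velocity $d\varphi^{-a(t)}(\pi\gamma')$. Since $\|d\varphi^a\|\le e^{|a|}$, we obtain
$$\operatorname{dist}\big(\gamma(t),\ \varphi^{a(t)}\gamma(0)\big)\le e^{2A}\epsilon_i. \tag{4.1}$$

For a component of type (i), the level curve projects to a closed curve in $\mathbb H^2$. Geodesics in $\mathbb H^2$ minimize distance, so (4.1) bounds its action by $e^{2A}\epsilon_i$. For each fixed $\rho\ge1$, the area of the component in $\{|\eta|\le\rho\}$ is then at most $\rho e^{2A}\epsilon_i$, which tends to zero. Reflect the component in its fibre if it has boundary there, and apply the monotonicity lemma. This shows that, for large $i$, all components of type (i) miss any given compact set.

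Since $u_i$ meets $\{|\eta|\le1\}$, there is a component $W_i$ of type (ii). Lift it so that one side lies over a fixed lift $\tilde x_-$ of $x_-$. The opposite side lies over a lift $\tilde x_+$ of $x_+$ at distance at most $A+o(1)$. After passing to a subsequence, $\tilde x_+$ is independent of $i$.

Let $\tilde\beta$ be the segment from $\tilde x_-$ to $\tilde x_+$, and let $\ell\in(0,A]$ be its length. By (4.1), each level arc of $W_i$ has action $\ell+o(1)$, and its projection converges to $\tilde\beta$. By Lemma 7, the projection of all of $W_i$ converges to $\tilde\beta$.

**Step 4: the limit.** The product of the point reflections at $\tilde x_\pm$ is a translation by $2\ell$. Let $Y$ be the quotient hyperbolic cylinder and $\beta^*$ its core geodesic. The two involutions of (M3) induce the same involution of $T^*Y$.

Reflection therefore doubles $W_i$ to a holomorphic annulus in $T^*Y$ with boundary on the level $\sigma_i$. For each fixed $\rho\ge1$, its area in $\{|\eta|\le\rho\}$ is at most $(4\ell+o(1))\rho$.

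We use the local form of Gromov compactness [F, Ta]. It says that proper holomorphic curves of bounded genus and locally bounded area subconverge, as currents and locally in the Hausdorff sense, to a proper holomorphic curve with positive integer multiplicities.

Our limit meets $\{|\eta|\le1\}$ and lies over $\beta^*$. By (M2) it is a sum of cylinders $P(\beta^*,c)$, each of area $4\ell\sqrt{\rho^2-c^2}$ in $\{|\eta|\le\rho\}$. Letting $\rho\to\infty$ in the area bound shows that there is exactly one cylinder, with multiplicity one. It has $|c|\le1$.

The annuli are calibrated by the symplectic form. They are therefore minimal, and their area measures converge to that of the limit. By Allard's theorem [Al], minimal surfaces converging in this way to a smooth surface of multiplicity one converge smoothly. Taking halves, $W_i$ converges smoothly to $P(\tilde\beta,c)$.

**Step 5: simplicity.** Let $\beta\subset S$ be the image of $\tilde\beta$. By strict convexity, it meets $\partial S$ only at its endpoints, and transversely there. Any self-intersection of $\beta$ would be a transverse interior crossing. Over it, $P(\beta,c)$ would have a transverse double point. Then so would $u_i$ for large $i$, although leaves are embedded. ∎

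## 5. A wall that meets $L$ in one arc

Proposition 8 controls individual leaves, but not the tangent spaces of the wall. We gain that control by inserting a standard family of leaves and stretching again.

**Proposition 9.** *There is an admissible structure whose wall meets $S$ transversely in a single arc from $x_-$ to $x_+$. This arc lies in one leaf.*

*Proof.* **Step 1: a disc that is standard near $S$.** Take an $r_0$-adapted $J$ and a small $\tau$, and use rescaled coordinates. By Lemma 6, the vertical segment of $K$ through $x_+$ meets $F_+$ in the line spanned by $e$. For $c\in[0,1]$, let $Q_c$ be the leaf for $J^\tau$ through $(x_+,ce)$.

Argue by contradiction from Proposition 8. For $\tau$ small, every $Q_c$ is as $C^1$-close as we like, in $\{|\eta|\le10\}$, to some $P(\beta,c')$. Here $\beta$ is one of finitely many simple geodesics, so by continuity it does not depend on $c$. We may take $c'=mc$, where $m=\langle e,\nu\rangle$. This is non-zero because $\beta$ is transverse to $\partial S$. Choose $\nu$ so that $m>0$.

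Let $(s,n)$ be Fermi coordinates along $\beta$, with $0\le s\le\ell$ on $\beta$, and let $(a,b)$ be the dual coordinates. Then $P(\beta,c')=\{n=0,\ b=c'\}$. The part of $Q_c$ in $\{|\eta|\le4\}$ lies in a graph
$$(n,b)=G_c(s,a),\qquad 0\le s\le\ell,\quad |a|\le5.$$
The map $G_c$ is $C^1$-close to $(0,mc)$, and its $n$-component vanishes at $s=0$ and $s=\ell$.

In $Q_0$, replace $G_0$ by $\chi(a)G_0$, where $\chi=0$ for $|a|\le2$ and $\chi=1$ for $|a|\ge3$. For small $\tau$, this gives an embedded symplectic disc $P\subset\Omega$. It is transverse to $\partial\Omega$, has boundary on $K$, misses the caps, and is homotopic to $Q_0$. It equals $P(\beta,0)$ in $\{|\eta|\le2\}$.

**Step 2: the framing.** By Proposition 5, $\partial_cQ_c|_{c=0}$ is a nowhere zero normal field along $Q_0$, tangent to $K$ along the boundary. On the graphical part it is represented by $\partial_cG_c|_{c=0}$, so it also defines such a field along $P$.

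Along the arc $\{a=0\}$, consider the fields $(G_c-G_0)/c$ for $0<c\le1$. They are nowhere zero because leaves are disjoint. They are multiples of $\partial_b$ at both ends of the arc. They tend to our normal field as $c\to0$, and are close to $m\partial_b$ at $c=1$.

Thus along this arc our field is homotopic to $\partial_b$, through nowhere zero fields tangent to $K$ at the ends. The rectangle $\{|a|\le2\}$ retracts onto the arc, preserving its sides $s=0$ and $s=\ell$. By homotopy extension, $P$ has a nowhere zero normal field that is tangent to $K$ along $\partial P$ and equals $\partial_b$ on that rectangle.

Extend this to a vector field tangent to $\partial\Omega$ and to $K$, and equal to $\partial_b$ near $P\cap\{|\eta|\le\frac32\}$. Its flow gives disjoint symplectic discs $P_c$, for $|c|\le\varepsilon$, with $P_0=P$. For small $\varepsilon$:

- the $P_c$ miss the caps;
- their boundaries lie on $K$ and cover a neighbourhood of $x_+$ in $K$;
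- $P_c=P(\beta,c)$ in a neighbourhood of $\{|\eta|\le1\}$.

**Step 3: making the $P_c$ holomorphic.** Along $\bigcup_cP_c$, choose a $J^\tau$-complex line field $\mathcal E$ transverse to the discs and equal to $\xi$ on $\partial\Omega$. Over $|a|\le3$, use a complement to $TP(\beta,0)$ fixed independently of $\tau$.

Let $J'$ be the structure along $\bigcup_cP_c$ that preserves $TP_c$ and agrees with $J^\tau$ on $\mathcal E$ and on $T\Omega/\mathcal E$. It equals $J^\tau$ wherever $TP_c$ is already complex. The planes $TP$ are complex outside the cutoff region, and arbitrarily close to complex inside it. So $J'$ is tame if first $\tau$ and then $\varepsilon$ are small enough.

Extend $J'$ to an admissible structure equal to $J^\tau$ on the rescaled region $\{|\eta|\le1\}$. Then $J'$ is $\tau$-adapted.

**Step 4: the second stretching.** Fix $J'$ and consider $(J')^{\tau'}$ as $\tau'\to0$. By (M2), the discs $P_c$ remain holomorphic, so they are leaves for every $\tau'$.

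By Proposition 8, the boundary of any leaf that meets $S$ passes arbitrarily close to $x_+$ once $\tau'$ is small. It then meets some $\partial P_c$, so the leaf equals $P_c$. Only $P_0$ meets $S$, and it does so in $\beta$. Near $\beta$, the wall is the hypersurface $T^*S|_\beta$, which is transverse to $S$. ∎

## 6. Proof of Theorem 2

Join $J_0$ to the structure of Proposition 9 by an admissible path $J_t$, $t\in[0,1]$. We turn the resulting isotopy of walls into a Hamiltonian isotopy.

**Step 1: completing the walls.** Use action-angle coordinates $(\varrho,\phi)$ for $g$ on the $z$-plane. Normalize them so that $dp_1\wedge dq_1=d\varrho\wedge d\phi$ and $\Delta=\{\varrho\le0\}$. For small $\varepsilon$, put
$$O=\{\varrho\ge-2\varepsilon,\ |q_2|\le\tfrac12,\ |p_2|\le R+1\}.$$
Then $L\cap O=B\cap O$. By Proposition 5 and compactness, each leaf for $J_t$ meets $O$ in a graph $w=w_{t,c}(\varrho,\phi)$ over $-2\varepsilon\le\varrho\le0$.

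Choose $\chi$ with $0\le\chi'\le1$, with $\chi(\varrho)=\varrho$ for $\varrho\le-\varepsilon$, and with $\chi=0$ for $\varrho\ge\varepsilon$. Replace each graph by
$$w=w_{t,c}(\chi(\varrho),\phi),\qquad \varrho\ge-2\varepsilon .$$
On the old graph, $\omega=(1+\mathcal J)\,d\varrho\wedge d\phi$, where $\mathcal J$ is the Jacobian of $w_{t,c}$ and $1+\mathcal J>0$. On the new graph, the coefficient is $1+\chi'(\varrho)\mathcal J(\chi(\varrho),\phi)$, which is also positive. The new graphs are still disjoint.

Add the planes $\{w=(0,c)\}$ for $|c|\ge R$. These miss the other leaves by Proposition 5(2). We obtain an isotopy of properly embedded hypersurfaces $H_t\cong\mathbb R^2\times\mathbb R$, starting at $H_0$. Each is foliated by symplectic planes, and all equal $H_0$ outside one compact set.

In $O$, the band $B$ is given by $\phi\in\{\phi_+,\phi_-\}$ and $p_2=0$. These equations do not involve $\varrho$. Transversality to the wall along the intersection is the condition $\partial_cp_2\neq0$, which the substitution preserves. So $H_1$ meets $L$ transversely in a single line, and this line lies in one of the symplectic planes.

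**Step 2: correcting the holonomy.** The characteristics of $H_t$ are transverse to its symplectic planes. So the leaf parameter $c$ is strictly monotone along them, and no characteristic stays in a compact set. Outside a compact set they are the $p_2$-lines of $H_0$.

It follows that every characteristic runs from $p_2=-\infty$ to $p_2=+\infty$ and meets each plane once. In particular,
$$\text{no characteristic of } H_1 \text{ meets } L \text{ twice.} \tag{6.1}$$

The holonomy from bottom to top is a smooth path $h_t$ of compactly supported symplectomorphisms of the $z$-plane, with $h_0=\mathrm{id}$. Since $H^1_c(\mathbb R^2)=0$, the path $s\mapsto h_{st}^{-1}$ has a compactly supported Hamiltonian.

The characteristics of a graph $\{q_2=G(z,p_2)\}$ are, up to the sign convention, the trajectories of the Hamiltonian $G$ with time $p_2$. Run the path $s\mapsto h_{st}^{-1}$ over a $p_2$-interval above $\Omega$, stationary near its ends and so slowly that its Hamiltonian satisfies $|G_t|<\frac12$. Replace that part of $H_t$ by the graph of $G_t$.

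This change misses $L$ and the rest of $H_t$. It preserves (6.1), and it makes the holonomy of every $H_t$ trivial.

**Step 3: an ambient isotopy.** Follow characteristics from the bottom, with a suitable parametrization. This gives embeddings $\iota_t:H_0\to X$ with image $H_t$, such that $\iota_0$ is the inclusion, $\iota_t=\iota_0$ outside a compact set, and $\iota_t^*\omega=\iota_0^*\omega$.

The form $\iota_t^*\big(\omega(\partial_t\iota_t,\cdot)\big)$ is closed and compactly supported. Since $H^1_c(\mathbb R^3)=0$, it has a compactly supported primitive. Extend the primitive to a compactly supported function on $X$ whose full differential along $H_t$ is $\omega(\partial_t\iota_t,\cdot)$. The resulting Hamiltonian isotopy $\Psi_t$ satisfies $\Psi_t\circ\iota_0=\iota_t$.

Replace $L$ by $\Psi_1^{-1}(L)$. Now $L$ meets $H_0$ transversely in a single line. By (6.1), this line projects injectively to the $z$-plane. The projection is also an immersion, because a Lagrangian transverse to a hypersurface is never tangent to its characteristics.

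**Step 4: straightening the band.** For small $\delta$ and $|s|\le2\delta$, the slice $L\cap\{q_2=s\}$ therefore projects diffeomorphically to an embedded line $\gamma_s$ in the $z$-plane. This line agrees with the $q_1$-axis outside a compact set. Since $\lambda|_L$ has a compactly supported primitive, $\int_{\gamma_s}\lambda_1=0$.

A compactly supported isotopy of such lines, with $\int\lambda_1=0$ throughout, extends to a compactly supported Hamiltonian isotopy of the plane. The family $\gamma_s$ is one such isotopy. There is also one from $\gamma_0$ to the axis: take a smooth isotopy and correct the integral by a bump far out.

We thus have Hamiltonian isotopies $n_s$ and $m_t$, starting at the identity, with $n_s(\gamma_s)=\gamma_0$ and $m_1(\gamma_0)=\{p_1=0\}$. Let $\chi(s)$ be a cutoff supported in $(-2\delta,2\delta)$ and equal to $1$ on $[-\delta,\delta]$. Put
$$k_{s,t}=m_{t\chi(s)}\circ n_{t\chi(s)s},$$
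and let $G_t(z,s)$ be the compactly supported Hamiltonian generating $t\mapsto k_{s,t}$.

On $T$, the flow of $G_t(z,q_2)$ preserves $q_2$, acts on $z$ by $k_{q_2,t}$, and changes $p_2$ by a bounded amount. We can therefore cut it off at large $|p_2|$ without changing its effect on $L$.

After this flow, $L\cap\{|q_2|\le\delta\}$ has the form $\{p_1=0,\ p_2=\mu(q_1,q_2)\}$. The Lagrangian condition gives $\partial\mu/\partial q_1=0$, and $\mu=0$ for large $|q_1|$. Hence $\mu=0$. This proves Theorem 2. ∎

## 7. Consequences

### Proof of Theorem 1

A primitive of $\lambda_{\rm can}|_L$ is constant on each end. Choose $F:\Sigma\to\mathbb R$ with those constant values on the ends, and translate $L$ by $-t\,dF$. This isotopy is fixed outside a compact subset of $L$, and it reduces us to the case of a compactly supported primitive.

Next, $L$ has no closed component. Such a component would lie over a compact subsurface with boundary, which embeds in a closed surface $M$. Choose a function on $M$ without critical points on that subsurface. Translating by a large multiple of its differential would displace the component from the zero section. But a closed exact Lagrangian in $T^*M$ must meet the zero section [G].

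We now induct on $b_1(\Sigma)$.

If $b_1=0$, then $\Sigma=\mathbb R^2$. Implanting $L$ in $T^*T^2$ gives a closed connected exact Lagrangian. By [A, K] it is homotopy equivalent to $T^2$, so $L$ is a plane. The theorem of Eliashberg and Polterovich [EP] says that a Lagrangian plane in $\mathbb R^4$ that is flat at infinity is carried to the flat plane by a compactly supported Hamiltonian isotopy.

If $b_1>0$, choose a properly embedded non-separating strip $\mathbb R\times[-1,1]\subset\Sigma$, with coordinates $(q_1,q_2)$. Choose a complete metric that is Euclidean on the strip and a product on the ends $[1,\infty)\times\partial\Sigma$. Arrange that the end coordinate $r$ equals $|q_1|$ on the strip.

Let $v$ be a vector field equal to $q_1\partial_{q_1}$ on the strip and to $r\partial_r$ on the ends. Set
$$\lambda=\lambda_{\rm can}-\kappa\,d\langle p,v\rangle .$$
Its Liouville field $Z$ is complete and satisfies $Z(r)=\kappa r$ on the ends. Since $\nabla v$ is bounded, $Z(|p|^2)\ge|p|^2$ for small $\kappa$. So $(T^*\Sigma,\lambda)$ is the completion of a Liouville domain. The cotangent bundle of the strip is a neck, and $L$ is a filling.

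By Theorem 2, we may assume that $L$ is the zero section over $\mathbb R\times[-\delta,\delta]$. The primitive of $\lambda_{\rm can}|_L$ is constant on this strip and compactly supported, so it vanishes there. Let
$$\Sigma'=\Sigma\setminus\big(\mathbb R\times[-\delta/2,\delta/2]\big).$$
This is a connected open surface of finite type with $b_1(\Sigma')=b_1(\Sigma)-1$. The Lagrangian $L\cap T^*\Sigma'$ is standard outside a compact subset of $T^*\Sigma'$ and has a compactly supported primitive. By induction, a Hamiltonian isotopy with compact support in $T^*\Sigma'$ takes it to the zero section. Extend this isotopy by the identity. ∎

### Proof of Corollary 3

Suppose $L$ meets $T_x^*M$ transversely in one point. Over a neighbourhood of $x$, it is then the graph of $dF$ for some function $F$. Extend $F$ over $M$ and translate $L$ by $-dF$. Now $L$ is the zero section near $x$, and we can choose the primitive of $\lambda_{\rm can}|_L$ to vanish there. Apply Theorem 1 to $M\setminus\{x\}$. ∎

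### Proof of Corollary 4

Let $\Lambda_i$ lie in the ideal boundary of $X_i$. The boundary connected sum $X=X_1\natural X_2$ is formed by joining $X_1$ and $X_2$ with a neck at a point of each link. The ends of $B$ are the two new strands of $\Lambda_1\#\Lambda_2$. For $X_1=X_2=\mathbb R^4$, this is the usual connected sum in $S^3$.

The two components of $X\setminus H_0$ are symplectomorphic to $X_1$ and $X_2$. The identification reparametrizes each half of the $q_2$-interval as a half-line, just as in the passage from $T^*\Sigma$ to $T^*\Sigma'$ above. Under it, fillings of $\Lambda_1\#\Lambda_2$ that equal $B$ near $H_0$ are exactly the boundary connected sums of fillings of $\Lambda_1$ and $\Lambda_2$. By Theorem 2, every filling is Hamiltonian isotopic to one of these. ∎
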